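# Deterministic Approximation of Minimum-Degree Spanning Trees Using Nearly-Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum-degree spanning tree problem asks for a spanning tree of a connected graph whose maximum degree is as small as possible. Let $\Delta^*$ denote the optimum. Degree $\Delta^*+1$ can be achieved sequentially, whereas the NC algorithm of Fürer and Raghavachari from 1990 loses a factor of $O(\log n)$. We give a deterministic parallel algorithm that finds a spanning tree of maximum degree at most $\lceil(1+\varepsilon)(\Delta^*-1)\rceil+2$, with nearly linear work and polylogarithmic depth. In particular, the problem has a $2$-approximation in NC, and degree $\Delta^*+2$ is attainable in NC whenever $\Delta^*$ is polylogarithmic. The approach uses early termination, as Terao did for matroid intersection: we stop the search for augmentations long before it is complete, and perform many augmentations together. The same algorithm runs in the semi-streaming model in $\mathrm{poly}(\varepsilon^{-1}\log n)$ passes.

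## 1 Introduction

The *minimum-degree spanning tree problem* is a textbook problem in approximation algorithms. Its input is a connected undirected graph $G=(V,E)$ with $n$ vertices and $m$ edges. The task is to find a spanning tree of smallest maximum degree, and we write $\Delta^*$ for this degree. Deciding whether $\Delta^*=2$ is the Hamiltonian path problem, so the problem is NP-hard.

Fürer–Raghavachari [FR94] gave a polynomial-time algorithm that achieves degree $\Delta^*+1$. Later work improved the running time. Duan–He–Zhang [DHZ20] obtained degree $(1+\varepsilon)\Delta^*+O(\varepsilon^{-2}\log n)$ in nearly linear time. Chekuri–Quanrud–Torres [CQT21] obtained degree $(1+\varepsilon)\Delta^*+O(1)$ in nearly quadratic time. Bhattacharya–Farokhnejad–Wang [BFW26] introduced *augmenting chains* and reached degree $\Delta^*+1$ in $\tilde O(mn^{3/4})$ time. Bhattacharya–Farokhnejad–Saranurak–Wang [BFSW26] announced degree $\lceil(1+\varepsilon)\Delta^*\rceil+1$ in nearly linear time. All of these algorithms are sequential.

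The parallel problem is older than these results. In 1990, Fürer–Raghavachari [FR90] gave an NC algorithm with degree $O(\Delta^*\log n)$. In the related distributed setting, Dinitz–Halldórsson–Izumi–Newport [DHIN19] achieved degree $O(\Delta^*+\log n)$. Both bounds are logarithmic when $\Delta^*=2$. To our knowledge, it has remained open whether any constant approximation ratio is possible in polylogarithmic depth, even with randomization and arbitrary polynomial work.

We answer this question affirmatively. The notation $\tilde O$ hides factors polynomial in $\log n$, and $\tilde O_\varepsilon$ also hides factors polynomial in $1/\varepsilon$.

**Theorem 1.** *For every $\varepsilon\in(0,1]$, a spanning tree of maximum degree at most $\lceil(1+\varepsilon)(\Delta^*-1)\rceil+2$ can be computed by a deterministic PRAM algorithm with $\tilde O_\varepsilon(m)$ work and $\tilde O_\varepsilon(1)$ depth.*

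Taking $\varepsilon=1$ gives degree at most $2\Delta^*$. That run also estimates $\Delta^*$, so we can run the algorithm again with $1/(2\Delta^*)\le\varepsilon\le1/\Delta^*$ and obtain degree $\Delta^*+2$. For polylogarithmic $\Delta^*$, this still takes nearly linear work and polylogarithmic depth. For example, in a graph with a Hamiltonian path we find a spanning tree of degree at most $4$. The algorithm also handles a separate degree bound for each vertex (Theorem 4). It does not reach the sequential bound $\Delta^*+1$.

Our algorithm shares the use of early termination with Terao's algorithm for matroid intersection [Ter24]. The latter interrupts the computation of an augmenting set [CLS+19, Bli21] once little remains to be gained, and it accepts the small loss. We terminate early in two places.

- We interrupt the marking process of [FR94] after $O(\varepsilon^{-1}\log n)$ rounds. The loss is absorbed by the slack in the degree bounds.
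- We eliminate congested augmenting chains only until one step removes at most half of them. The remaining chains are then spread out enough to contain a large augmenting set.

Our chains are a variant of those of [BFW26]. The main additional ingredient is a way to execute many of them at once. We charge each subtree used by a chain to the heavy path containing its root. We prove that few such charges cannot block all short chains, and that chains with different charges rarely interfere.

As in [Ter24], the interrupted algorithm has a small state from which the role of each input element can be recomputed. This yields a semi-streaming algorithm.

**Theorem 2.** *For every $\varepsilon\in(0,1]$, a spanning tree of maximum degree at most $\lceil(1+\varepsilon)(\Delta^*-1)\rceil+2$ can be computed deterministically from an adversarially ordered edge stream, using $\tilde O(n/\varepsilon^2)$ bits of memory and $O(\varepsilon^{-5}\log^9 n)$ passes.*

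## 2 Preliminaries

### 2.1 Notation

**Graphs.** We assume that $G$ is simple and that $n\ge3$. The number of connected components of a graph $H$ is $c(H)$. For a function $\omega$ on $V$, we write $\omega(W)=\sum_{v\in W}\omega(v)$. Let $L=\lfloor\log_2n\rfloor+1$.

**Forests.** We root every tree of a spanning forest $F$. A vertex counts as its own ancestor and descendant. A *subtree* always means the set $T_x$ of all descendants of a vertex $x$, which is its *root*. Thus two subtrees are nested or disjoint. If $x$ has a parent, the edge to that parent is the *parent edge* of $T_x$. If both ends of an edge $e$ lie in one tree, $P(e)$ is the tree path between them.

**Heavy Paths.** Join each non-leaf vertex to one child with the largest subtree. This partitions $V$ into *heavy paths* [ST83]. The ancestors of a vertex lie on at most $L$ heavy paths. The roots of disjoint subtrees lie on different heavy paths.

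**Parallel Primitives.** We use sorting, prefix sums, rooting a forest, depths, subtree sizes, and ancestor and lowest-common-ancestor queries. All have deterministic implementations with nearly linear work and polylogarithmic depth [JáJ92]. These are the only external results that our proofs need.

### 2.2 Degree Bounds and the Marking Process

Let $D\colon V\to\{2,\dots,2n\}$ be degree bounds, and put $\omega(v)=D(v)-2$. We work under the condition

$$
\omega(W)\ \ge\ (1+\varepsilon)\bigl(c(G-W)-1\bigr)\qquad\text{for all }W\subseteq V. \tag{T}
$$

This is a version, with slack, of Win's sufficient condition for a bounded-degree spanning tree [Win89].

**Lemma 3.** *Suppose that $G$ has a spanning tree in which each vertex $v$ has degree at most $b(v)\le n-1$. Then (T) holds for $D(v)=\lceil(1+\varepsilon)(b(v)-1)\rceil+2$.*

*Proof.* Delete the vertices of $W$ from that tree one at a time. Deleting $v$ increases the number of components by at most $b(v)-1$. Hence $c(G-W)-1\le\sum_{v\in W}(b(v)-1)\le\omega(W)/(1+\varepsilon)$. ∎

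We will derive Theorem 1 from the following statement.

**Theorem 4.** *Given $G$, $D$ and $\varepsilon\in(0,1]$, a deterministic algorithm with $\tilde O_\varepsilon(m)$ work and $\tilde O_\varepsilon(1)$ depth either finds a spanning tree in which each vertex $v$ has degree at most $D(v)$, or correctly reports that (T) fails.*

Throughout the paper, let
$$h=\lceil\log_{1+\varepsilon}(2n^2)\rceil+1=O(\varepsilon^{-1}\log n).$$
Note that $(1+\varepsilon)^{h-1}>\omega(V)$.

A spanning forest $F$ is *feasible* if $\deg_F(v)\le D(v)$ for every $v$. A vertex is *saturated* if equality holds. The next definition is the marking process of [FR94], restricted to a subtree and run in synchronous rounds.

**Definition 5 (Marking).** Let $X$ be a subtree of a feasible forest $F$. Let $A_0(X)$ be the set of unsaturated vertices in $X$. Obtain $A_{t+1}(X)$ from $A_t(X)$ by adding the vertices of $P(e)$ for every edge $e\in E$ with both ends in $A_t(X)$. We write $A(X)=A_h(X)$.

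**Lemma 6 (Rewiring; essentially from [FR94]).** *Let $v\in A_t(X)$, and let $Y$ be the vertex set of the component of $F[A_t(X)]$ that contains $v$. We can replace $F[Y]$ by a spanning tree of $G[Y]$ so that the forest stays feasible and $v$ is unsaturated.*

*Proof.* We use induction on $t$. For $t=0$ no change is needed. If $v\in A_{t-1}(X)$, we apply the induction hypothesis.

Otherwise, $v$ is an internal vertex of $P(e)$ for an edge $e=uu'$ with $u,u'\in A_{t-1}(X)$. Let $Y_u$ and $Y_{u'}$ be the components of $F[A_{t-1}(X)]$ containing $u$ and $u'$. Both lie in $Y$, and they are disjoint because $v$ separates them in $F$. By induction, we rewire them so that $u$ and $u'$ are unsaturated.

Let $d$ be an edge of $P(e)$ incident with $v$. It lies inside neither component, so it still separates $u$ from $u'$. Replacing $d$ by $e$ keeps the forest feasible and lowers the degree of $v$. ∎

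## 3 Augmenting Sets of Chains

In this section, $F$ is a feasible forest with $f\ge2$ trees. We define short augmenting chains, show that they are hard to block, and give a condition under which many of them can be executed together.

The first lemma justifies stopping the marking process after $h$ rounds.

**Lemma 7 (Early Termination).** *Every subtree $X$ has a subset $B_X$ such that $X\setminus B_X\subseteq A(X)$ and*
$$c\bigl(G[X\setminus B_X]\bigr)\ \ge\ 1+\frac{\omega(B_X)}{1+\varepsilon}.$$

*Proof.* Let $B_t=X\setminus A_t(X)$. There is a $t<h$ with $\omega(B_{t+1})\ge\omega(B_t)/(1+\varepsilon)$. Otherwise we would have $\omega(B_{h-1})\ge1$, and therefore $\omega(B_0)\ge(1+\varepsilon)^{h-1}>\omega(V)$. Fix such a $t$, and set $B_X=B_t$ and $B=B_{t+1}$.

We claim that $c(F[X\setminus B])\ge1+\omega(B)$. This is clear if $B=\emptyset$, so suppose that $B\ne\emptyset$. All vertices of $B$ are saturated, at most one edge of $F$ leaves $X$, and $F[B]$ has at most $|B|-1$ edges. Hence at least $D(B)-1-(|B|-1)=D(B)-|B|$ edges of $F[X]$ are incident with $B$. Counting vertices minus edges gives
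$$c(F[X\setminus B])\ge(|X|-|B|)-\bigl(|X|-1-D(B)+|B|\bigr)=1+\omega(B).$$

By Definition 5, every component of $F[X\setminus B]=F[A_{t+1}(X)]$ meets $A_t(X)$. Moreover, each edge of $G[A_t(X)]$ has both ends in one such component. Thus $c(G[A_t(X)])\ge1+\omega(B)\ge1+\omega(B_X)/(1+\varepsilon)$. ∎

The following definition describes a sequence of evictions. A tree attaches itself to a vertex $z_1$. To make room, $z_1$ releases the subtree of one of its children, which attaches itself to $z_2$, and so on.

**Definition 8 (Chains; a variant of [BFW26]).** A *partial chain* of length $k$, where $1\le k\le h$, consists of subtrees $X_0,\dots,X_{k-1}$ and edges $e_i=w_iz_{i+1}\in E\setminus F$ for $0\le i<k$, such that

- (a) $X_0$ is an entire tree of $F$;
- (b) $w_i\in A(X_i)$ and $z_{i+1}\notin X_i$ for $0\le i<k$;
- (c) the root of $X_i$ is a child of $z_i$ for $1\le i<k$.

A *chain* is a partial chain together with one of two kinds of *ending*. A *free ending* requires $z_k$ to be unsaturated. A *subtree ending* is a further subtree $X_k$ with $z_k\in A(X_k)$.

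The subtrees of one chain may overlap, and its vertices and edges may repeat.

**Definition 9 (Resources).** Every heavy path is a *resource* of capacity $1$. Every unsaturated vertex $z$ is a separate resource of capacity $D(z)-\deg_F(z)$. For each of its subtrees, a chain *uses* the heavy path containing the root of that subtree. If its ending is free, it also uses $z_k$.

We write $\operatorname{cap}(\rho)$ for the capacity of a resource $\rho$. A chain makes at most $h+1$ uses, counted with multiplicity.

**Lemma 10.** *Assume (T), and forbid any set of resources of total capacity at most $f-2$. Then some chain uses no forbidden resource.*

*Proof.* Call a subtree *allowed* if its root is not on a forbidden heavy path. Let $Z_j$ be the set of last vertices $z_k$ of the partial chains that have length $k\le j$ and only allowed subtrees. Thus $\emptyset=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_h$.

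Suppose that the lemma fails. Then the following two statements hold.

1. Every unsaturated vertex of $Z_h$ is forbidden.
2. $Z_h\cap A(X)=\emptyset$ for every allowed subtree $X$.

Fix $j<h$. A *candidate* is an entire tree of $F$, or a subtree rooted at a child of a vertex of $Z_j$. There are at least $f+\sum_{z\in Z_j}(\deg_F(z)-1)$ candidates.

If $X'\subsetneq X$ are candidates, then the parent of the root of $X'$ belongs to $X\cap Z_j$. This has two consequences. First, the candidates that avoid $Z_j$ are pairwise disjoint. Second, mapping every other candidate to a vertex of $Z_j$ of least depth in it is injective. Hence the number of candidates that avoid $Z_j$ is at least
$$f+\sum_{z\in Z_j}(\deg_F(z)-2)=f+\omega(Z_j)-\sum_{z\in Z_j}\bigl(D(z)-\deg_F(z)\bigr).$$
By statement 1, the last sum is at most the total capacity of the forbidden vertices. Since these candidates are disjoint, each forbidden heavy path contains the root of at most one of them. The family $\mathcal X$ of allowed candidates that avoid $Z_j$ therefore satisfies
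$$|\mathcal X|\ge f+\omega(Z_j)-(f-2)=\omega(Z_j)+2.$$

Take the sets $B_X$ from Lemma 7, and let $W=Z_{j+1}\cup\bigcup_{X\in\mathcal X}B_X$. For $X\in\mathcal X$, the set $X\setminus B_X$ is disjoint from $W$, by statement 2 and the disjointness of $\mathcal X$.

Consider an edge $wz$ with $w\in X\setminus B_X$ and $z\notin X$. If it belongs to $F$, it is the parent edge of $X$, and so $z\in Z_j$. Otherwise, $X$ and $wz$ start a partial chain or extend one of length at most $j$. In both cases $z\in Z_{j+1}$. It follows that every component of $G[X\setminus B_X]$ is a component of $G-W$. Lemma 7 and (T) now give
$$
|\mathcal X|+\sum_{X\in\mathcal X}\frac{\omega(B_X)}{1+\varepsilon}
\ \le\ c(G-W)\ \le\ 1+\frac{\omega(Z_{j+1})+\sum_{X\in\mathcal X}\omega(B_X)}{1+\varepsilon}.
$$
Thus $\omega(Z_{j+1})\ge(1+\varepsilon)(\omega(Z_j)+1)$ for every $j<h$. This yields $\omega(Z_h)\ge(1+\varepsilon)^h>\omega(V)$, a contradiction. ∎

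**Definition 11 (Augmenting Sets).** The *anchors* of a chain are the roots of its subtrees and its last vertex $z_k$. A family $\Pi$ of chains is an *augmenting set* if

- (i) no anchor of a chain in $\Pi$ lies in a subtree of another chain in $\Pi$; and
- (ii) at most $\operatorname{cap}(z)$ chains in $\Pi$ have a free ending at any unsaturated vertex $z$.

**Lemma 12.** *If $\Pi$ is an augmenting set, then there is a feasible forest with $f-|\Pi|$ trees.*

*Proof.* By (i), subtrees of different chains are disjoint. We also have the following property.

$(*)$ No end of an edge $e_i$ of one chain lies in a subtree of another chain.

Indeed, $w_i$ lies in $X_i$, and $z_k$ is an anchor. For $1\le i<k$, a subtree containing $z_i$ also contains the root of $X_i$, which is an anchor.

Add an auxiliary vertex, and join it to the root of every tree that is not the first subtree $X_0$ of a chain in $\Pi$. Call the resulting forest $\hat F$. It has one *main* component, and one further component $X_0$ for each chain. By $(*)$, the edges of a chain have their ends in its own $X_0$ or in the main component. In this proof, $P(e)$ denotes a path in $\hat F$.

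*Step 1: shortening each chain.* Fix a chain, and let $A^*$ be the union of $A(X)$ over all its subtrees $X$. Let $k'$ be the least index with $z_{k'}\in A^*$. If there is no such index, let $k'=k$; in this case the ending is free.

Let $i_0$ be the largest index $i<k'$ such that $e_i$ has exactly one end in $X_0$. As long as $i_s<k'-1$, let $i_{s+1}$ be the largest index $i<k'$ such that $e_i$ has exactly one end in $X_{i_s+1}$, and let $d_{s+1}$ be the parent edge of $X_{i_s+1}$. By Definition 8(b), these indices exist and $i_{s+1}\ge i_s+1$. The process ends with $i_p=k'-1$ for some $p\ge0$.

Write $g_s=e_{i_s}$, $u_s=w_{i_s}$ and $v_s=z_{i_s+1}$. The construction has the following properties.

- The edge $g_0$ joins $X_0$ to the main component. Each $g_s$ with $s\ge1$ has both ends in one component of $\hat F$.
- For $s\ge1$, the edge $d_s$ lies on $P(g_s)$, but on no $P(g_{s'})$ with $s'>s$. In particular, $d_1,\dots,d_p$ are distinct.
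- For $s\ge1$, the edge $d_s$ is incident with $v_{s-1}$, and $v_{s-1}\notin A^*$.

*Step 2: the sets to be rewired are disjoint.* For $0\le s\le p$, let $Y_s$ be the component of $F[A(X_{i_s})]$ that contains $u_s$. If $v_p\in A^*$, choose a subtree $X$ of the chain with $v_p\in A(X)$, and let $Y_{p+1}$ be the component of $F[A(X)]$ that contains $v_p$. Each of these sets is connected in $F$ and contained in $A^*$. Thus none contains both ends of an edge $d_s$.

Fix $s\le p$. The vertex $v_s$ and the paths $P(g_{s+1}),\dots,P(g_p)$ form a connected subgraph of $\hat F$, because $v_{s'}$ lies on $P(g_{s'+1})$ for each $s'<p$. This subgraph meets every $Y_{s'}$ with $s'>s$.

If $s\ge1$, the subgraph does not contain $d_s$, and $d_s$ separates $u_s$ from $v_s$. So $Y_s$ lies on one side of $d_s$, while all later sets lie on the other. If $s=0$, then $Y_0$ and the later sets lie in different components of $\hat F$.

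Hence the sets $Y_s$ of one chain are pairwise disjoint. Sets of different chains are disjoint because they lie in disjoint subtrees.

*Step 3: the exchanges.* For each chain and for $s=1,\dots,p$ in this order, add $g_s$ and remove $d_s$. When $g_s$ is added, $P(g_s)$ is still intact. It contains no earlier $d_{s'}$ of the same chain by Step 1, and no edge removed by another chain by $(*)$. Each exchange therefore preserves acyclicity and the vertex sets of the components.

Next add the edge $g_0$ of every chain. These edges join distinct components to the main component, so they create no cycle.

Every tree $F[Y_s]$ is still present. This follows from Step 2, and from the fact that an edge removed by another chain has an end in a subtree of that chain. Replace each $F[Y_s]$ by the tree that Lemma 6 provides for its designated vertex, which is $u_s$ for $s\le p$ and $v_p$ for $s=p+1$. Finally, delete the auxiliary vertex. The result is a spanning forest of $G$ with $|\Pi|$ more edges than $F$.

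*Step 4: the degrees.* Among all ends of the added edges $g_s$, over all chains and counted with multiplicity, exactly one lies in each rewired set. It is the designated vertex, for which Lemma 6 has made room. So all vertices in rewired sets respect their bounds.

Now consider an end of an added edge outside the rewired sets. If it is $v_s$ with $s<p$, the removal of $d_{s+1}$ compensates for it. Otherwise it is the vertex of a free ending, and (ii) guarantees enough room. The new forest is therefore feasible. ∎

## 4 Approximation Algorithm using Nearly-Linear Work and Polylogarithmic Depth

This section proves Theorem 4 and then Theorem 1. We call a computation *efficient* if it is deterministic and takes $\tilde O_\varepsilon(m)$ work and $\tilde O_\varepsilon(1)$ depth.

A *block* consists of a vertex and its $2^j-1$ nearest proper ancestors, for some $j\ge0$. There are $O(n\log n)$ blocks. A block with $j\ge1$ is the disjoint union of two blocks, called its *halves*. Any path in $F$ can be partitioned into $O(\log n)$ blocks using ancestor tables.

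We first run the marking process for all subtrees at once.

**Lemma 13.** *We can efficiently compute numbers $a_t(v)$, for $v\in V$ and $0\le t\le h$, such that for every ancestor $x$ of $v$,*
$$v\in A_t(T_x)\iff\operatorname{depth}(x)\le a_t(v).$$
*Given an augmenting set, the forest of Lemma 12 can then be constructed efficiently.*

*Proof.* Let $a_0(v)=\operatorname{depth}(v)$ if $v$ is unsaturated, and let $a_0(v)=-1$ otherwise. For an edge $e=uu'$ with both ends in one tree, define
$$\operatorname{val}_t(e)=\min\{a_t(u),\,a_t(u'),\,\operatorname{depth}(\operatorname{lca}(u,u'))\}.$$
Suppose that $v$ lies on $P(e)$ and that $x$ is an ancestor of $v$. By induction, both ends of $e$ lie in $A_t(T_x)$ exactly when $\operatorname{depth}(x)\le\operatorname{val}_t(e)$. We may therefore set
$$a_{t+1}(v)=\max\Bigl\{a_t(v),\ \max_{e:\,v\in P(e)}\operatorname{val}_t(e)\Bigr\}.$$

To evaluate this expression, every edge sends its value to the $O(\log n)$ blocks that partition its path. Each block keeps the maximum it receives. In decreasing order of size, blocks then pass their maxima to their halves. We also record a maximizing edge for each pair $(t,v)$.

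The recorded edges let us follow the recursion in Lemma 6. It has depth at most $h$, and calls at the same depth concern disjoint vertex sets. Each call adds at most one recorded edge and removes at most one edge of $F$, which is found by an ancestor query. Step 1 of Lemma 12 needs only $O(h^2)$ membership tests per chain. Since $|\Pi|<n$, the whole construction is efficient. ∎

We next represent chains as paths in a network. We restrict attention to subtree endings $T_x$ for which $x$ is the deepest vertex on its heavy path with $z_k\in A(T_x)$. Every subtree ending can be replaced by one of this form without changing the resources used, so Lemma 10 remains valid. Each vertex now admits at most $L+1$ endings.

**The Chain Network.** The network has a source, a sink, and $h$ copies of the family of blocks, indexed by $0,\dots,h-1$. It also has a node $(z,i)$ for each $z\in V$ and $1\le i\le h$, and an *end node* for each vertex and each ending at that vertex. The arcs are as follows.

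1. The source has an arc to the block $\{x\}$ in copy $0$, for each root $x$ of $F$.
2. Within each copy, every block of size at least two receives an arc from each of its halves.
3. Consider an ordered pair $(w,z)$ with $wz\in E\setminus F$. By Lemma 13, the vertices $x$ with $w\in A(T_x)$ and $z\notin T_x$ form an interval of the ancestors of $w$. Partition this interval into blocks. In every copy $i$, each of these blocks has an arc to $(z,i+1)$, labelled by $(w,z)$.
4. For $i<h$, the node $(z,i)$ has an arc to the block $\{x\}$ in copy $i$, for each child $x$ of $z$.
5. The node $(z,i)$ has an arc to each end node of $z$. Each end node has an arc to the sink.

Within one copy, there is exactly one path from $\{x\}$ to each block containing $x$, and no path to any other block. Hence source–sink paths correspond bijectively to chains. The network has $O(nh\log n)$ nodes and $O(mh\log n)$ arcs, and its nodes fall into $O(h\log n)$ topological levels.

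Assign each copy of a singleton block $\{x\}$ to the heavy path of $x$. Assign each end node to the resource used by its ending. For a source–sink flow, the *load* of a resource is the total flow through the nodes assigned to it. To forbid a resource, we delete those nodes.

There are at most $hn^{3h}(n+1)\le n^{4h+2}$ chains. Put
$$J=(4h+2)L+1,\qquad\theta=\frac{f-1}{2(h+1)J},$$
so that the number of chains is at most $2^{J-1}$.

The next lemma is our second use of early termination. Path counting is a known tool for parallel and distributed flow and matching algorithms; see [Coh95, LPP15, HHS23].

**Lemma 14.** *We can efficiently either conclude that (T) fails, or find an integral flow of value $N\ge1$ in the chain network under which every resource $\rho$ has load at most $2N\operatorname{cap}(\rho)/\theta$.*

*Proof.* Send one unit of flow along every surviving source–sink path. The flow on an arc is the number of paths from the source to its tail, multiplied by the number of paths from its head to the sink. These numbers have $O(J)$ bits and can be computed level by level.

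Let $N_0$ be the initial number of paths. In step $i=1,2,\dots$, forbid every resource $\rho$ whose load is at least $N_{i-1}\operatorname{cap}(\rho)/\theta$, and let $N_i$ be the number of surviving paths. If a count is zero, report that (T) fails. Otherwise, stop at the first step with $N_i\ge N_{i-1}/2$. Since $N_0\le2^{J-1}$, there are at most $J$ steps.

Before step $i$, the loads sum to at most $(h+1)N_{i-1}$. So this step forbids resources of total capacity at most $(h+1)\theta$. Over all steps, the forbidden capacity is at most $(f-1)/2$. It is an integer smaller than $f-1$, and hence is at most $f-2$. By Lemma 10, a report that (T) fails is correct.

If we stop at step $i$ without such a report, every resource has load at most $N_{i-1}\operatorname{cap}(\rho)/\theta\le2N_i\operatorname{cap}(\rho)/\theta$. ∎

To round this flow, we use pairwise independence and conditional expectations, in the manner of Luby [Lub93] and Berger–Rompel–Shor [BRS94].

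**Lemma 15.** *Consider $M\ge1$ items, where each item $C$ has sets $U(C)\subseteq U^+(C)$ with $|U^+(C)|\le r$. Suppose that every element belongs to at most $d$ of the sets $U(C)$, where $1\le d\le\mathrm{poly}(M)$ and $r\ge1$. We can deterministically select at least $M/(16rd)$ items such that $U(C)\cap U^+(C')=\emptyset$ for all distinct selected items $C,C'$. The work is $Mr\cdot\mathrm{polylog}(Mr)$ and the depth is $\mathrm{polylog}(Mr)$.*

*Proof.* Let $j=\lceil\log_2(2rd)\rceil$, so that $2rd\le2^j<4rd$. If $M<2^j$, a single item suffices. Otherwise, keep $M'$ items, where $M'$ is the largest power of two not exceeding $M$.

A *conflict* is a triple $(C,C',\rho)$ with $C\ne C'$ and $\rho\in U(C)\cap U^+(C')$. Initially there are at most $M'rd$ conflicts. We show how to keep exactly half of the items and at most a quarter of the conflicts.

Pair up the items, and give the pairs distinct nonzero codes in $\mathbb F_2^q$, where $q=O(\log M)$. For $\sigma\in\mathbb F_2^q$, keep the first or second item of a pair according to the inner product of $\sigma$ with its code. If $\sigma$ is uniform, two distinct items both survive with probability at most $1/4$.

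We fix the bits of $\sigma$ one at a time, never increasing the conditional expectation of the number of surviving conflicts. To compute this expectation, write the survival indicator of $C$ as $(1+s_C)/2$, with $s_C\in\{-1,1\}$. The number of surviving conflicts is $\sum_\rho(u_\rho u^+_\rho-u_\rho)$, where
$$u_\rho=\sum_{C:\,\rho\in U(C)}\frac{1+s_C}{2},\qquad u^+_\rho=\sum_{C:\,\rho\in U^+(C)}\frac{1+s_C}{2}.$$
Suppose that a prefix of $\sigma$ has been fixed. Let $s'_C$ be the value of $s_C$ when all remaining bits are zero. Call the part of a code in the unfixed positions its *suffix*. The conditional expectations are as follows.

- $\mathbb E[s_C]=s'_C$ if the suffix of $C$ is zero, and it is $0$ otherwise.
- $\mathbb E[s_Cs_{C'}]=s'_Cs'_{C'}$ if the two suffixes agree, and it is $0$ otherwise.

We can thus evaluate the expectation by sorting the incidences by element and suffix, and summing signs within each group.

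After $j$ halvings, there are $M''=M'/2^j$ items and at most $M'rd/4^j\le M''/2$ conflicts. Delete every item that is the second member of a conflict. At least $M''/2\ge M/(16rd)$ items remain. ∎

The bound $d\le\mathrm{poly}(M)$ is no restriction, since $d$ can always be replaced by $\min\{d,M\}$.

**Lemma 16.** *From a flow as in Lemma 14, we can efficiently obtain a nonempty augmenting set of size $\Omega\bigl((f-1)\varepsilon^3/\log^5n\bigr)$.*

*Proof.* We first decompose the flow into weighted paths, one topological level at a time. At a node with throughput $y$, the weights of the arriving partial paths partition the interval $[0,y)$. So do the flows on the outgoing arcs. We compute the common refinement by prefix sums and sorting, and extend each piece along its arc. This increases the number of partial paths by at most the out-degree of the node. The result is a list of $M_0$ weighted chains with the same loads as the flow, where $M_0$ is at most the number of arcs carrying flow.

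Replace a chain of weight $y$ by $\lfloor2M_0y/N\rfloor$ copies. The total number $M$ of copies satisfies $M_0\le M\le2M_0$. Each resource $\rho$ is used at most $d_0\operatorname{cap}(\rho)$ times, where $d_0=4M_0/\theta$. Since some heavy path is used, $d_0\ge1$.

For each unsaturated vertex $z$, distribute the copies with a free ending at $z$ evenly among $\operatorname{cap}(z)$ *slots*. Each slot receives at most $\lceil d_0\rceil\le2d_0$ copies. Empty slots need not be stored.

For a copy $C$, let $U(C)$ consist of its slot, if it has one, and the heavy paths that it uses. Let $U^+(C)$ consist of its slot and all heavy paths containing an ancestor of one of its anchors. Apply Lemma 15 with $r=(h+2)L+1$ and $d=2d_0$.

The selected chains have distinct slots, so Definition 11(ii) holds. If an anchor of $C'$ lay in a subtree $T_x$ of another selected chain $C$, then the heavy path of $x$ would belong to $U(C)\cap U^+(C')$. Hence Definition 11(i) holds too. The number of selected chains is at least
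$$\frac{M_0}{32rd_0}=\frac{f-1}{256(h+1)Jr}.$$
This quantity is positive, and $(h+1)Jr=O(h^3\log^2n)=O(\varepsilon^{-3}\log^5n)$. ∎

Algorithm 1 combines these steps.

> **Algorithm 1: spanning tree with degree bounds $D$**
>
> 1. Let $F=(V,\emptyset)$.
> 2. While $F$ has at least two trees:
>    1. Root $F$ and compute its heavy paths.
>    2. Run $h$ rounds of marking for all subtrees (Lemma 13).
>    3. Compute a flow with small loads (Lemma 14). If that procedure reports that (T) fails, stop with this report.
>    4. Round the flow to an augmenting set $\Pi$ (Lemma 16).
>    5. Augment $F$ along $\Pi$ (Lemmas 12 and 13).
> 3. Return $F$.

*Proof of Theorem 4.* By Lemma 12, the forest stays feasible. By Lemma 14, any report of failure is correct. By Lemma 16, each completed iteration multiplies $f-1$ by at most $1-\Omega(\varepsilon^3/\log^5n)$. Thus there are $O(\varepsilon^{-3}\log^6n)$ iterations, and each is efficient. ∎

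*Proof of Theorem 1.* For an integer $b\le n-1$, run Algorithm 1 with $D(v)=\lceil(1+\varepsilon)(b-1)\rceil+2$ for all $v$. By Lemma 3, a failed run proves that $b<\Delta^*$.

We perform a binary search, maintaining a lower value known to be smaller than $\Delta^*$ and an upper value whose run has succeeded. The initial values are $1$ and $n-1$. After $O(\log n)$ runs the two values are consecutive, so the upper value is at most $\Delta^*$. The tree found for that value has the claimed degree. ∎

## 5 Approximation Algorithm in the Semi-Streaming Model

We now implement Algorithm 1 when the edges are available only as a stream. The only large part of the chain network is the set of arcs of type 3. We leave these arcs implicit, much as [Ter24] leaves the large distance layers implicit. Before rounding, we make the flow sparse by the standard device of cancelling cycles during a pass; see, e.g., [AJJ+22].

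*Proof of Theorem 2.* We store $F$, its heavy paths and its ancestor tables. One round of Lemma 13 takes one pass, in which every arriving edge updates the maxima of $O(\log n)$ blocks. The values $a_t(v)$ and the recorded edges occupy $\tilde O(nh)$ bits.

We also store all nodes of the chain network and all arcs not of type 3. There are $\tilde O(nh)$ of them. When an edge arrives, its arcs of type 3 can be reconstructed from $F$ and $a_h$. A source–sink path contains at most $h$ such arcs. Hence $O(h)$ passes suffice to count, for every node, the paths from the source and the paths to the sink. These counts determine all loads, so Lemma 14 takes $O(hJ)$ passes. The counters occupy $\tilde O(nh^2)$ bits.

**Claim 17.** *With one more pass and $\tilde O(nh^2)$ bits of memory, we can store an integral flow that uses $\tilde O(nh)$ arcs and has the same throughput at every node as the flow of Lemma 14.*

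*Proof.* When an arc of type 3 arrives, we compute its flow from the stored counts. If this flow is positive, we store the arc and its label.

The arcs of type 3 form a bipartite multigraph between copies of blocks and nodes $(z,i)$. We keep the stored ones acyclic as an undirected graph. If a new arc closes a cycle, that cycle has even length. Alternately add and subtract the same integer along it, choosing the integer so that all flows stay nonnegative and at least one becomes zero. Then discard the arcs of flow zero.

This operation preserves the total at every node. The stored arcs of type 3 form a forest on $\tilde O(nh)$ nodes, and each flow value has $O(J)$ bits. ∎

The stored flow has the same value and loads as the original one, and every source–sink path in its support is a chain. We can therefore apply Lemma 16 to it in memory. Here $M_0=\tilde O(nh)$, and each chain takes $\tilde O(h)$ bits. The augmentation needs only $F$, the selected chains, and the data recorded in Lemma 13, so it requires no further pass.

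One iteration thus uses $O(hJ)=O(\varepsilon^{-2}\log^3n)$ passes and $\tilde O(n/\varepsilon^2)$ bits. One run of Algorithm 1 uses $O(\varepsilon^{-5}\log^9n)$ passes.

It remains to choose $b$ without increasing the order of this bound. For $i=0,1,\dots$, let $\beta_i=(1+\varepsilon/3)^i$ and $D_i=\lceil(1+\varepsilon/3)\beta_i\rceil+2$. We run Algorithm 1 with accuracy $\varepsilon/3$ and the uniform bound $D_0$. Whenever it reports failure, we increase $i$ by one and continue from the current forest, which remains feasible.

By the proof of Lemma 3, no failure occurs once $\beta_i\ge\Delta^*-1$. Hence there are $O(\varepsilon^{-1}\log n)$ failed iterations in addition to the $O(\varepsilon^{-3}\log^6n)$ completed ones. Every index that we reach satisfies $\beta_i\le(1+\varepsilon/3)(\Delta^*-1)$. Since $(1+\varepsilon/3)^2\le1+\varepsilon$, we have
$$D_i\le\lceil(1+\varepsilon)(\Delta^*-1)\rceil+2\le2n$$
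throughout. This gives the stated degree, memory and number of passes. ∎

## 6 Concluding Remarks

Stopping both the marking process and the elimination of chains early leads to a deterministic approximation algorithm for minimum-degree spanning trees with nearly linear work and polylogarithmic depth. It gives a constant approximation ratio in NC, and the ratio can be made arbitrarily close to one when $\Delta^*$ is large.

Two questions remain. The first is whether degree $\Delta^*+1$ can be achieved in NC, even for $\Delta^*=2$. This corresponds to $\varepsilon=0$ in (T), where Lemmas 7 and 10 no longer give logarithmic bounds. The second is whether degree $\Delta^*+O(1)$ can be achieved in NC for all values of $\Delta^*$. Our algorithm gives $\Delta^*+2$ for every graph, but its depth is then polynomial in $\Delta^*$.
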